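\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ind}{Index}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\B{\mathcal{B}}
\def\cA{\mathcal{A}}
\def\cK{\mathcal{K}}
\def\Si{\Sigma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\qed}{\hfill\ensuremath{\Box}\par\medskip}
\newenvironment{proof}{\smallskip\noindent{\it Proof.}\hskip\labelsep}{\qed}

\begin{document}

\title{Area estimates for surfaces with positive and bounded mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
Most compactness theorems for surfaces in a 3-manifold begin with an upper bound for the area. We prove that in any closed orientable Riemannian 3-manifold, a surface of genus at most $g$ that bounds a domain, and whose mean curvature lies between two positive constants, has area at most $C\sqrt{g/\log g}$. This order of growth is optimal. When the Ricci curvature is positive the argument also covers minimal surfaces, and it improves the linear estimate of Choi and Wang to $Cg/\log g$.
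\end{abstract}

\section{Introduction.}

A basic question about a closed embedded surface of constant mean curvature $H$ in a 3-manifold $N$ is whether its topology controls its area. If it does, then it also controls the total curvature, and a sequence of such surfaces can concentrate curvature only at finitely many points. For minimal surfaces the answer depends on $N$. When the Ricci curvature is positive, Choi and Wang~\cite{cw}, using~\cite{yy}, bound the area by a linear function of the genus. In a flat torus there are embedded minimal surfaces of fixed genus and arbitrarily large area~\cite{tr}.

For $H>0$, Meeks and Tinaglia~\cite{mt2} prove that in a flat torus the area is bounded by a non-explicit function of $H$ and the genus. Their proof rests on their curvature estimates for disks in $\R^3$~\cite{mt3}, and hence on Colding-Minicozzi theory. In a general $N$, area bounds for separating surfaces are known under a bound on the Morse index~\cite{bst}, see also~\cite{sat}. To our knowledge it has remained open whether a bound on the genus suffices. For instance, the compactness theorem in~\cite{sun} has an area bound among its hypotheses.

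The following theorem answers this question, with no assumption on the curvature of $N$ and with the sharp dependence on the genus.

\begin{theorem}\label{main}
Given a closed orientable Riemannian 3-manifold $N$ and $0\le a\le b$, there exists $C=C(N,a,b)$ with the following property. Let $\Si$ be the boundary of a smooth domain $\Omega\subset N$. Suppose that $\Si$ has genus at most $g$, $g\ge2$, and that $a\le H\le b$.
\begin{itemize}
\item[i.] If $a>0$, then $\area\Si\le C\sqrt{g/\log g}$.
\item[ii.] If $a=0$ and $N$ has positive Ricci curvature, then $\area\Si\le C\,g/\log g$.
\end{itemize}
\end{theorem}

Here $H$ is the trace of the second fundamental form $A$ with respect to the unit normal $\nu$ pointing into $\Omega$. It need not be constant, and nothing is assumed about its derivatives. If $\Si$ is disconnected, its genus is the sum of the genera of its components. When $H_2(N;\Z_2)=0$, every closed embedded surface bounds a domain. After lifting to the universal cover, case (ii) therefore applies to all closed embedded minimal surfaces in $N$, and it shows that the linear growth allowed by~\cite{cw} never occurs. We do not know the optimal order in case (ii).

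Our starting point is an idea in the work of Bourni and Tinaglia~\cite{bt} on geodesic disks. Total curvature controls the area of an intrinsic ball, up to a mean curvature term that can be absorbed, and small total curvature forces flatness even when $H\neq0$. We apply this at a small scale to the whole surface at once and find that, if the area is large compared with the genus, then most of $\Si$ is flat at that scale. For minimal disks a related count appears in~\cite{cm}. Since $N$ has finite volume, most of the flat pieces must then lie very close to another sheet of $\Si$, and the sign of $H$ forbids this.

In Section~\ref{flat} we bound the area of the part of $\Si$ that is not flat, Lemma~\ref{bad}. In Section~\ref{gap} we study the distance between neighboring sheets and bound the area of the flat part, Theorem~\ref{key}. In Section~\ref{CW} we prove Theorem~\ref{main} and show that case (i) is optimal, Remark~\ref{sharp}. Section~\ref{MT} contains a local version, Theorem~\ref{local}, from which we obtain a curvature estimate for constant mean curvature disks in $N$, Corollary~\ref{disk}. In Section~\ref{index} we deduce that the Morse index of a constant mean curvature boundary is comparable to its genus, Corollary~\ref{indgen}.

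\section{Total Curvature and Flatness}\label{flat}

In this section and the next we work in an open set $O\subset N$, possibly $O=N$. The surface $\Si$ is properly embedded in $O$ and is the relative boundary of an open set $\Omega\subset O$ lying on one side of it. We assume $0\le a\le H\le b$. Unless otherwise stated, $C$ and $c$ are positive constants that depend only on $N,a,b$ and may change from line to line. We write $B_s(x)$ and $\dist$ for balls and distance in $N$, and $\B_s(x)$ and $d$ for their intrinsic counterparts in $\Si$. By the Gauss equation, the Gaussian curvature $K$ of $\Si$ satisfies
\begin{equation}\label{gauss}
\left|K+\tfrac12|A|^2\right|\le C .
\end{equation}

Fix an isometric embedding $N\subset\R^m$ and let $P(x)$ be the orthogonal projection of $\R^m$ onto $T_x\Si$. For small constants $\eta,s_0>0$ define
\[
\tilde r(x)=\sup\{s\le\dist(x,N\setminus O):|P(y)-P(z)|\le\eta\text{ for all }y,z\in\B_s(x)\},
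\qquad r=\min\{\tilde r,s_0\}.
\]
Both functions are positive and 1-Lipschitz on $\Si$.

Let $D_x$ be the component of $\Si\cap B_{r(x)/2}(x)$ containing $x$. If $\eta$ and $s_0$ are small then, in normal coordinates at $x$, $D_x$ is part of a graph over a disk in $T_x\Si$ with gradient at most $1/10$. This is seen by lifting segments from $T_x\Si$ to $\Si$. In particular $D_x$ divides $B_{r(x)/2}(x)$ into two components, and
\begin{equation}\label{graph}
d(x,z)\le2\dist(x,z)\ \text{ for }z\in D_x,\qquad \area\B_s(x)\le Cs^2\ \text{ for }s\le r(x)/2.
\end{equation}
We fix such an $\eta$, small enough also for Allard's theorem~\cite[Theorem 24.2]{si} to apply to graphs with gradient at most $2\eta$. The constant $s_0=s_0(N,b)$ will be decreased finitely many times.

The first lemma is a $C^1$ form of the estimates in~\cite{cs} and~\cite[Theorem 2.1]{bt}. It does not bound $|A|$, and for this reason it needs no hypothesis on $\nabla H$.

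\begin{lemma}\label{eps}
There exists $\e_0>0$ such that, if $s_0$ is small enough, $\tilde r(x)<s\le s_0$ and $\dist(x,N\setminus O)>2s$, then
\[\int_{\B_{2s}(x)}|A|^2\ge\e_0.\]
\end{lemma}

\begin{proof}
Otherwise there are surfaces $\Si_i$, points $x_i$ and radii $s_i\to0$ as in the statement with $\int_{\B_{2s_i}(x_i)}|A|^2\to0$. Let $y_i$ minimize $\tilde r(y)/(2s_i-d(x_i,y))$ on $\B_{2s_i}(x_i)$ and put $\rho_i=\tilde r(y_i)$. The minimum is less than $1/2$. Hence
\[
\B_{2\rho_i}(y_i)\subset\B_{2s_i}(x_i),\qquad \dist(y_i,N\setminus O)>2\rho_i,\qquad \tilde r\ge\rho_i/4\ \text{ on }\B_{3\rho_i/2}(y_i).
\]
Dilate $\R^m$ by $1/\rho_i$. For each $z\in\B_{3/2}(y_i)$, the ball $\B_{1/4}(z)$ now contains a graph over the disk of radius $1/5$ in $T_z\Si_i$, with gradient at most $2\eta$. Its mean curvature vector in $\R^m$ has length at most $C\rho_i\to0$. By Allard's theorem, $P$ is uniformly H\"older continuous on $\B_\delta(z)$ for a fixed $\delta>0$.

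On the same graph $\int|\nabla P|^2\le C\int|A|^2+C\rho_i^2\to0$. By the Poincar\'e inequality and the H\"older bound, the oscillation of $P$ on $\B_\delta(z)$ tends to zero, uniformly in $z$. Chaining such balls along geodesics from $y_i$, the oscillation of $P$ on $\B_{3/2}(y_i)$ tends to zero as well. This contradicts $\tilde r(y_i)=1$.
\end{proof}

We combine this with the relation between area and total curvature. In~\cite[Section 4]{bt} that relation is used below the injectivity radius. The version we need has no such restriction and is proved in the Appendix, Lemma~\ref{tube}.

\begin{lemma}\label{bad}
Let $s\le s_0$ and let $E\subset\Si$ satisfy $\dist(E,N\setminus O)>4s$. If $E_{4s}$ is the intrinsic $4s$-neighborhood of $E$, then
\[
\area\{x\in E:r(x)<s\}\le Cs^2\int_{E_{4s}}(1+|A|^2).
\]
\end{lemma}

\begin{proof}
Choose a maximal family $x_1,\dots,x_k\in E\cap\{r<s\}$ for which the balls $\B_{2s}(x_j)$ are disjoint. By Lemma~\ref{eps}, $k\le\e_0^{-1}\int_{E_{4s}}|A|^2$. The balls $\B_{4s}(x_j)$ cover $E\cap\{r<s\}$. By Lemma~\ref{tube} their union has area at most $16\pi ks^2+8s^2\int_{E_{4s}}|K|$, and we conclude by \eqref{gauss}.
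\end{proof}

\section{Frankel's distance estimate localized}\label{gap}

Let $\lambda\in\R$ be the minimum of $\Ric(v,v)$ over unit vectors $v$ tangent to $N$. This section is devoted to the following inequality.

\begin{theorem}\label{key}
There exists $C_1=C_1(N,b)$ with the following property. Let $t>0$ be such that $\kappa:=\lambda+\frac{a}{8t}>0$. Let $\phi:\Si\to[0,1]$ be a Lipschitz function with compact support that vanishes where $r<40t$. Then
\[
\int_\Si\phi^2\le\frac{C_1}{t}+\frac3\kappa\int_\Si|\nabla\phi|^2 .
\]
\end{theorem}

Surfaces in $\R^3$ with constant $H>0$ and bounded $|A|$ have a one-sided neighborhood of definite thickness~\cite{mt1}. Theorem~\ref{key} is an integral substitute for this fact that requires no curvature bound.

We first define the thickness. Let $U_x$ be the component of $B_{r(x)/2}(x)\setminus D_x$ into which $\nu$ points, and set
\[
w(x)=\dist(x,\Si\cap U_x)\in(0,\infty].
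\]
Because $\Si$ is properly embedded, $\Si\cap U_x$ is relatively closed in $B_{r(x)/2}(x)$. If $x'\in\Si$ is sufficiently close to $x$, then $D_x$ and $D_{x'}$ meet $B_{r(x)/4}(x)$ in the same graph, so $U_x$ and $U_{x'}$ agree in that ball. For such $x'$,
\begin{equation}\label{loc}
\min\{w(x'),r(x)/5\}=\min\{\dist(x',\Si\cap U_x),r(x)/5\}.
\end{equation}
It follows that the \emph{thin part} $T=\{w<r/10\}$ is open and that $w$ is locally Lipschitz on $T$. It also follows that $\{w\le2t,\ r\ge40t\}$ is a closed subset of $\Si$ contained in $T$.

\begin{lemma}\label{vol}
For every $t>0$, $\area\{w>t,\ r\ge40t\}\le C_1/t$.
\end{lemma}

\begin{proof}
Let $\{x_j\}$ be a maximal subset of $\{w>t,\ r\ge40t\}$ with mutual intrinsic distances at least $4t$. The sets $V_j=U_{x_j}\cap B_{t/3}(x_j)$ have volume at least $ct^3$. We claim that they are disjoint.

Let $q\in V_j$ and let $z$ be a point of $\Si$ nearest to $q$. A shortest geodesic from $q$ to $z$ stays in $B_t(x_j)$, and it cannot leave $U_{x_j}$ before meeting $\Si$. Since $w(x_j)>t$, it must end on $D_{x_j}$. By \eqref{graph}, $d(x_j,z)<2t$. If also $q\in V_i$, then $d(x_i,x_j)<4t$ and so $i=j$.

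Thus there are at most $Ct^{-3}$ points $x_j$. The balls $\B_{4t}(x_j)$ cover the set in question, and each has area at most $Ct^2$ by \eqref{graph}.
\end{proof}

On the thin part we use the second variation of length between two sheets, as in Frankel's theorem~\cite{fr}. In our situation the geodesic need not be normal to the first sheet, and the second sheet need not be a graph. The resulting error is absorbed by taking a power of $w$.

\begin{lemma}\label{super}
If $s_0$ is small enough, then $f=w^{1/3}$ satisfies, in the sense of distributions on $T$,
\[
\Delta_\Si f\le-\frac13\left(\lambda+\frac a{4w}\right)f .
\]
\end{lemma}

\begin{proof}
Fix $x\in T$ and put $\ell=w(x)$. Let $\gamma:[0,\ell]\to N$ be a unit speed geodesic from $x$ to a nearest point $y\in\Si\cap U_x$. It is normal to $\Si$ at $y$. After its last intersection with $D_x$, $\gamma$ enters $\Omega$ and does not meet $\Si$ again before $y$. Therefore
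\[\gamma'(\ell)=-\nu(y).\]
Let $v=\gamma'(0)$. Choose an orthonormal basis $e_1,e_2$ of $v^\perp$ with $e_1\in T_x\Si$, and extend it by parallel transport along $\gamma$. Then $T_x\Si$ has an orthonormal basis
\[
\tau_1=e_1,\qquad\tau_2=\mu e_2+\sigma v,\qquad \mu^2+\sigma^2=1,
\]
and $\sigma^2=1-\langle v,\nu(x)\rangle^2$. In normal coordinates at $x$, $\gamma$ is a segment ending above the graph $D_x$, so $\langle v,\nu(x)\rangle\ge-1/10$. Considering the two possible signs of this product, we get
\begin{equation}\label{xend}
-H(x)\langle v,\nu(x)\rangle\le b\,\sigma^2 .
\end{equation}

For $p,q\in\R$, let $\beta$ be the affine function on $[0,\ell]$ with $\beta(0)=p$ and $\beta(\ell)=q$. Set
\[
I_i(p,q)=\frac{(p-q)^2}{\ell}-q^2A_y(e_i,e_i)-\int_0^\ell\beta^2K_N(\gamma',e_i),
\]
where $K_N$ is the sectional curvature of $N$. The number $I_i(0,1)$ is a second variation of length with $x$ fixed and $y$ moving in $\Si$. Since $y$ is a nearest point, $I_i(0,1)\ge0$. Hence $I_i(p,q)$ is convex in $q$. Moreover
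\begin{equation}\label{sums}
I_1(1,1)+I_2(1,1)\le-H(y)-\lambda\ell,\qquad
I_1(1,\tfrac12)+I_2(0,\tfrac12)\le\frac1{2\ell}-\frac{H(y)}4+C\ell .
\end{equation}

Let $q_1=\mu^2+\sigma^2/2$ and $q_2=\mu$. In normal coordinates $\xi$ on $\Si$ at $x$, define
\[
W(\xi)=\dist\left(\exp^\Si_x(\xi_1\tau_1+\xi_2\tau_2),\ \exp^\Si_y(q_1\xi_1e_1+q_2\xi_2e_2)\right).
\]
Near $x$ this function is smooth, and $W\ge w$ by \eqref{loc}. At $x$ we have $W=w$ and $|\nabla W|^2=\sigma^2$. Applying the second variation formula in the directions $\xi_1$ and $\xi_2$ and adding gives
\[
\Delta_\Si W(x)\le I_1(1,q_1)+I_2(\mu,\mu)-H(x)\langle v,\nu(x)\rangle .
\]
By convexity, $I_1(1,q_1)\le\mu^2I_1(1,1)+\sigma^2I_1(1,\frac12)$. Also $I_2(\mu,\mu)=\mu^2I_2(1,1)$. We add the non-negative term $\sigma^2I_2(0,\frac12)$ and use \eqref{xend} and \eqref{sums} to obtain
\[
\begin{split}
\Delta_\Si W(x)&\le-\mu^2\left(H(y)+\lambda\ell\right)+\sigma^2\left(\frac1{2\ell}-\frac{H(y)}4+C\ell+b\right)\\
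&\le-\frac a4-\lambda\ell+\frac{2}{3}\frac{\sigma^2}{\ell}.
\end{split}
\]
The last step holds because $\ell\le s_0$ and $s_0$ is small.

Thus $W^{1/3}$ is a smooth function that touches $f$ from above at $x$ and satisfies the desired inequality there. Since $x\in T$ was arbitrary, $f$ satisfies the inequality in the viscosity sense. The right-hand side is continuous, so it also holds in the sense of distributions~\cite{is}.
\end{proof}

\noindent\textit{Proof of Theorem~\ref{key}.}
Let $\chi$ be a non-increasing Lipschitz function equal to $1$ on $[0,t]$ and to $0$ on $[2t,\infty]$. The function $\chi(w)\phi^2/f$ is non-negative, Lipschitz and compactly supported in $T$, so we may use it as a test function in Lemma~\ref{super}. The term containing $\chi'$ is non-positive, because $\nabla f\cdot\nabla w\ge0$. Hence
\[
\frac13\int_T\left(\lambda+\frac a{4w}\right)\chi(w)\phi^2
\le\int_T\chi(w)\left(2\phi\,\frac{\nabla f\cdot\nabla\phi}{f}-\phi^2\frac{|\nabla f|^2}{f^2}\right)
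\le\int_\Si|\nabla\phi|^2 .
\]
Where $\chi(w)\ne0$ we have $\lambda+a/(4w)\ge\kappa>0$. Therefore $\kappa\int_{\{w\le t\}}\phi^2\le3\int_\Si|\nabla\phi|^2$. On the other hand, $\int_{\{w>t\}}\phi^2\le C_1/t$ by Lemma~\ref{vol}.
\qed

\section{Choi-Wang area estimate generalized}\label{CW}

We now take $O=N$ and apply Theorem~\ref{key} to a logarithmic cut-off, as in~\cite{cs}, but in the variable $r$.

\medskip
\noindent\textit{Proof of Theorem~\ref{main}.}
Write $\cA=\area\Si$ and $\cK=\int_\Si(1+|A|^2)$. By \eqref{gauss} and the Gauss-Bonnet Theorem,
\begin{equation}\label{gb}
\cA\le\cK\le C\cA+8\pi g .
\end{equation}
We may assume that $\cA$ is larger than any given constant depending on $N,a,b$. If $\cK\ge\cA^{5/2}$, then \eqref{gb} gives $\cA\le Cg^{2/5}$, which is stronger than both conclusions. So we assume $\cK<\cA^{5/2}$.

Let
\[
t=4C_1/\cA,\qquad s=c_0\sqrt{\cA/\cK},
\]
where $c_0\le s_0$ is a constant so small that Lemma~\ref{bad} gives $\area\{r<s\}\le\cA/4$. Then $s/t\ge c\cA^{1/4}$ and, $\cA$ being large,
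\[
L:=\log\frac{s}{40t}\ge\frac15\log\cA\ge1 .
\]
Let $\phi=0$ where $r\le40t$, $\phi=1$ where $r\ge s$, and $\phi=L^{-1}\log(r/40t)$ in between. Since $|\nabla r|\le1$, Lemma~\ref{bad} at the scales $e^{-j}s$ yields
\[
\int_\Si|\nabla\phi|^2\le\frac1{L^2}\sum_{0\le j\le L}\frac{\area\{r<e^{-j}s\}}{(e^{-j-1}s)^2}\le\frac{C\cK}{L}.
\]
The number $\kappa=\lambda+a/(8t)$ is at least $c\cA$ in case (i), and equals $\lambda>0$ in case (ii). In both cases Theorem~\ref{key} applies and gives
\[
\frac34\cA\le\int_\Si\phi^2\le\frac14\cA+\frac{C\cK}{\kappa L}.
\]
With \eqref{gb} this becomes $\kappa\cA\log\cA\le C\cA+Cg$. As $\cA$ is large, the term $C\cA$ can be absorbed on the left. We conclude that
\[
\cA^2\log\cA\le Cg\ \text{ in case (i)},\qquad \cA\log\cA\le Cg\ \text{ in case (ii)}.
\]
If $\cA\le g^{1/4}$ there is nothing to prove. Otherwise $\log\cA\ge\frac14\log g$, and the theorem follows.
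\qed

\begin{remark}\label{sharp}\rm
For any $0<a<b$, the order $\sqrt{g/\log g}$ is attained in the flat torus $\R^3/\Z^3$. The examples are disconnected, and their mean curvature is arbitrarily close to a constant. Each component imitates a doubly periodic surface of Lawson~\cite{la} with small necks.

Write $\varrho=|x|$ for $x\in\R^2$. Let $G$ be the $\Z^2$-periodic Green function, normalized so that $\Delta G=-2\pi$ away from $\Z^2$ and
\[G=\log\varrho-\tfrac\pi2\varrho^2+O(\varrho^4)\quad\text{near }0.\]
The remainder is harmonic, and its order comes from the symmetries of the square. For small $\tau>0$ define a radial function $u_0$ by
\[
\frac{u_0'}{\sqrt{1+u_0'^2}}=\tau\left(\frac1\varrho-\pi\varrho\right),
\]
starting from $u_0=0$ at the radius where the right-hand side equals $1$. The graphs of $\pm u_0$ form the neck of a nodoid of mean curvature $2\pi\tau$.

Put $\varrho_1=\tau^{1/4}$. There is a constant $c_\tau=\tau\log(1/\tau)+O(\tau)$ such that, for $\varrho_1\le\varrho\le2\varrho_1$ and $j=0,1,2$,
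\[
\varrho_1^{j-2}\,|D^j(u_0-\tau G-c_\tau)|\le C(\tau^3\varrho_1^{-4}+\tau\varrho_1^2)=o(\tau).
\]
Around each lattice point, use a cut-off function on this annulus to pass from $u_0$ to $\tau G+c_\tau$, and call the result $u$. At distance at least $\varrho_1$ from $\Z^2$ we have $u>0$, $\Delta u=-2\pi\tau+o(\tau)$ and $|Du|^2|D^2u|\le C\tau^2$. Hence $\{|x_3|<u\}$ is a smooth domain, its boundary has mean curvature $2\pi\tau(1+o(1))$, and its height is at most $C\tau\log(1/\tau)$.

Now fix $H_*\in(a,b)$. For a large integer $k$, take $\tau=H_*/(2\pi k)$ and dilate by $1/k$. In $\R^3/\Z^3$ we obtain a surface with $H=H_*+o(1)$, genus $k^2+1$ and area at least $1$, lying in a slab of height $Ck^{-2}\log k$. We can stack $n=\lfloor ck^2/\log k\rfloor$ such slabs. The union of the surfaces has genus $g=n(k^2+1)$ and area at least $n\ge c\sqrt{g/\log g}$.
\end{remark}

\section{Meeks-Tinaglia curvature estimate generalized}\label{MT}

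The area estimate has a local form, in which nothing is assumed about the area of $\Si$ near the boundary of $O$.

\begin{theorem}\label{local}
Given $0<a\le b$, an open set $O\subset N$ and a compact set $Z\subset O$, there exists $C=C(N,a,b,O,Z)$ with the following property. If $\Si$ is as in Section~\ref{flat} and has genus at most $g$, $g\ge1$, then
\[\area(\Si\cap Z)\le C\sqrt g.\]
\end{theorem}

In place of \eqref{gb} we use Ilmanen's local Gauss-Bonnet estimate~\cite[Theorem 3]{il}. It implies that a surface $M$ properly immersed in a ball of radius $2\rho$ in $\R^m$ satisfies
\[
\int_{M'}|A_M|^2\le C\left(\int_M|\vec H_M|^2+\mathrm{genus}(M)+\rho^{-2}\area M\right),
\]
where $M'$ is the part of $M$ in the concentric ball of radius $\rho$. Suppose that $O'\subset O''\subset O$ are open and $\dist(O',N\setminus O'')\ge\delta$, where $0<\delta\le1$. Cover $O'$ by Euclidean balls of radius $c\delta$ whose doubles meet $N$ inside $O''$ and split into a bounded number of disjoint families. The genera of disjoint open subsets of $\Si$ add up to at most $g$. Summing over the balls, we get
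\begin{equation}\label{lgb}
\int_{\Si\cap O'}(1+|A|^2)\le C\left(g+\delta^{-2}\area(\Si\cap O'')\right).
\end{equation}

\noindent\textit{Proof of Theorem~\ref{local}.}
Let $O_\rho$ be the $\rho$-neighborhood of $Z$, and fix $\rho_*\le1$ with $O_{2\rho_*}\subset O$. Since $\Si$ is proper, $\alpha(\rho)=\area(\Si\cap O_\rho)$ is finite for $\rho\le\rho_*$. Given $0<\rho<\rho+\delta\le\rho_*$ and a small $\e=\e(N,a,b)$, put
\[s=\e\delta g^{-1/4},\qquad t=\e s^2.\]
Then $s\le s_0$, $40t\le s/2$ and $\kappa\ge a/(16t)$. By Lemma~\ref{bad} and \eqref{lgb},
\[
\area(O_\rho\cap\{r<s\})\le Cs^2\left(g+\delta^{-2}\alpha(\rho+\delta)\right)\le C\sqrt g+C\e^2\alpha(\rho+\delta).
\]
Let $\phi$ be the product of two cut-off functions. The first equals $1$ on $O_\rho$ and is supported in $O_{\rho+\delta/2}$. The second vanishes where $r\le s/2$ and equals $1$ where $r\ge s$. We can arrange that $|\nabla\phi|\le C/s$, so Theorem~\ref{key} gives
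\[
\area(O_\rho\cap\{r\ge s\})\le C\e^{-3}\delta^{-2}\sqrt g+C\e\,\alpha(\rho+\delta).
\]
Adding the two inequalities and fixing $\e$, we find
\[
\alpha(\rho)\le C\delta^{-2}\sqrt g+\tfrac18\alpha(\rho+\delta).
\]
Iterate this along $\rho_j=(1-2^{-j})\rho_*$, $j\ge1$. Because $\alpha(\rho_*)<\infty$ and $\sum4^j8^{-j}<\infty$, we obtain $\alpha(\rho_*/2)\le C\rho_*^{-2}\sqrt g$.
\qed

A ball of radius $2$ in $\R^3$ embeds isometrically in a flat torus. Theorem~\ref{local} therefore bounds the area in every unit ball of a connected, properly embedded surface in $\R^3$ with finite genus and $0<a\le H\le b$. In particular, such a surface has at most cubic area growth.

Together with the main theorem of~\cite{bt}, it also gives a curvature estimate for disks. In $\R^3$ this is due to Meeks and Tinaglia~\cite{mt3}. They also prove an intrinsic version, which we do not recover.

\begin{corollary}\label{disk}
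Given $0<a\le b$, there exists $R_0=R_0(N,b)>0$, and for each $R\le R_0$ a constant $C=C(N,a,b,R)$, with the following property. Let $\Si\subset\overline{B}_{2R}(p)$ be a compact embedded disk with $\partial\Si=\Si\cap\partial B_{2R}(p)$ and constant mean curvature $H\in[a,b]$. Then
\[\sup_{\Si\cap B_R(p)}|A|\le C.\]
\end{corollary}

\begin{proof}
For small $R_0$ the set $B_{2R}(p)$ is a topological ball, and $\Si$ separates it. By Theorem~\ref{local} and \eqref{lgb}, $\int_{\Si\cap B_{3R/2}(p)}|A|^2\le C$. The constants in those proofs do not depend on $p$.

Next we bound the injectivity radius. Let $X=\frac12\nabla\dist(p,\cdot)^2$. If $R_0$ is small, then $\dvg_\Si X\ge3/2$ and $b|X|\le1/2$. A simple geodesic loop of length $\ell$ in $\Si$ bounds a disk $D\subset\Si$, and the divergence theorem gives $\area D\le2R\ell$. By \eqref{gauss}, $K\le C$, so Gauss-Bonnet gives $\pi\le\int_DK\le C\ell$. By Klingenberg's lemma, the injectivity radius of $\Si$ is therefore at least $c$ at points of $B_{3R/2}(p)$.

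Suppose now that the conclusion fails along a sequence of disks. Rescale each by $|A|$ at a maximum point of $|A|\dist(\cdot,\partial B_{3R/2}(p))$ in $B_{3R/2}(p)$. A subsequence converges smoothly, as pointed immersions, to a complete minimal immersion $M\to\R^3$. The limit has $|A|(0)=1$, finite total curvature and infinite injectivity radius. In particular $M$ is diffeomorphic to the plane, and the immersion is proper~\cite{jm}.

Being a limit of embeddings, it has no transverse self-intersections. By the local description of intersections of minimal surfaces, any two of its sheets through a point coincide. So it is a finite covering of an embedded surface. No non-trivial finite group acts freely on the plane, and hence $M$ is embedded.

For an embedded minimal surface with injectivity radius at least $s$ at $0$ and $\int_{\B_s(0)}|A|^2\le\Lambda$, Theorem 1.1 of~\cite{bt} gives $|A|^2(0)\le C(\Lambda)s^{-2}$. This minimal case is due to Colding and Minicozzi. Letting $s\to\infty$ contradicts $|A|(0)=1$.
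\end{proof}

\section{Index and Genus}\label{index}

Let $\Si$ be closed, and let $\ind\Si$ be the index of the quadratic form
\[
Q(u)=\int_\Si|\nabla u|^2-\left(|A|^2+\Ric(\nu,\nu)\right)u^2 .
\]
For constant $H$, it differs by at most one from the index under volume preserving variations.

A conjecture of Schoen and of Marques and Neves asserts that, in positive Ricci curvature, the index of an embedded minimal hypersurface grows at least linearly with its first Betti number, see~\cite{ne}. For surfaces with constant $H>0$ in an arbitrary $N$, a linear bound is known when $H$ is sufficiently large~\cite{ah}, and non-explicit bounds are given in~\cite{bst,sat}. Theorem~\ref{main} yields the linear bound for boundaries, for every $H>0$.

\begin{corollary}\label{indgen}
Let $\Si$ be as in either case of Theorem~\ref{main}, and let $g\ge0$ be its genus. Then, with $C=C(N,a,b)$,
\[
C^{-1}(1+g)\le1+\ind\Si\le C(1+g).
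\]
\end{corollary}

Apart from the area estimate, the proof uses known methods. Upper bounds for the index in terms of area and genus are found in~\cite{em}. Bounding Betti numbers by comparison with a scalar Schr\"odinger operator goes back to~\cite{hsu,bb}. For $H=0$ the estimate of~\cite{cw} could replace ours, and we make no claim of novelty in that case.

\begin{proof}
Let $\cA$ and $\cK$ be as in Section~\ref{CW}, and let $\rho=1+|A|^2$. Multiplying the metric of $\Si$ by $\rho$ gives a metric with Laplacian $\rho^{-1}\Delta_\Si$ and area $\cK$. By Lemma~\ref{heat}, the numbers of eigenvalues of $-\Delta_\Si$ and of $-\rho^{-1}\Delta_\Si$ below a fixed constant are at most $C\cA$ and $C\cK$ respectively. Since $|A|^2+\Ric(\nu,\nu)\le C\rho$, we get $\ind\Si\le C\cK$. The upper bound follows from \eqref{gb} and Theorem~\ref{main}.

By the Bochner formula, the operator $\rho^{-1}(\nabla^*\nabla+K)$ on $T^*\Si$ has a kernel of dimension $2g$. Keep the original metric and connection on this bundle, and use the new metric on the base. The operator is then a connection Laplacian plus the potential $K/\rho$. The heat trace of such an operator is at most the rank of the bundle times the heat trace of the scalar operator with the same potential~\cite{hsu}. So, if $\mu_j$ are the eigenvalues of $\rho^{-1}(-\Delta_\Si+K)$,
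\[
g\le\sum_je^{-t\mu_j}\qquad\text{for all }t>0 .
\]
Since $|K|/\rho\le C$, we have $\mu_j\ge-C$, and $\sum e^{-\mu_j}\le C\cK$ by Lemma~\ref{heat}. Furthermore \eqref{gauss} gives
\[
\int_\Si|\nabla u|^2+\left(K-\frac\rho4\right)u^2\ge\frac34Q(u)+\frac14\int_\Si\left(|\nabla u|^2-Cu^2\right).
\]
Hence at most $\ind\Si+C\cA$ of the $\mu_j$ are less than $1/4$. Using \eqref{gb}, for $t\ge1$ we obtain
\[
g\le e^{Ct}\left(\ind\Si+C\cA\right)+Ce^{-t/4}(g+\cA).
\]
Fixing a large $t$ gives $g\le C(\ind\Si+\cA)$. By Theorem~\ref{main}, the term $C\cA$ is at most $g/2$ once $g$ is large. This proves the lower bound.
\end{proof}

\section{Appendix}

We collect here two auxiliary facts. The first is a classical type of inequality, see~\cite{ha}.

\begin{lemma}\label{tube}
Let $x_1,\dots,x_k$ be points of a Riemannian surface such that $U=\bigcup_j\B_s(x_j)$ has compact closure. Then
\[\area U\le\pi ks^2+\frac{s^2}2\int_U|K|.\]
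\end{lemma}

\begin{proof}
Follow each unit speed geodesic from each $x_j$ for as long as it realizes the distance to $\{x_1,\dots,x_k\}$, and for time at most $s$. Call this time $l$. Up to a null set, these segments cover $U$ exactly once. The area element is $J\,dt\,d\theta$, where $J\ge0$, $J''=-KJ$, $J(0)=0$ and $J'(0)=1$. Thus $J'\le1+\int_0^l|K|J$ on $[0,l]$, and so
\[
\int_0^lJ\le\frac{s^2}2\left(1+\int_0^l|K|J\right).
\]
Integrate in $\theta$ and sum over $j$.
\end{proof}

\begin{lemma}\label{heat}
Let $\Si\subset N$ be a closed two-sided surface with $|H|\le b$. Give $\Si$ either the induced metric or that metric multiplied by $1+|A|^2$. In both cases the eigenvalues $\lambda_j\ge0$ of the Laplacian satisfy $\sum_je^{-\lambda_j}\le C\area\Si$, the area being taken in the same metric.
\end{lemma}

\begin{proof}
It suffices to prove the Sobolev inequality
\begin{equation}\label{sob}
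\|u\|_2\le C(\|\nabla u\|_1+\|u\|_1).
\end{equation}
Indeed, applying \eqref{sob} to $u^2$ and using H\"older's inequality gives the Nash inequality $\|u\|_2^2\le C\|u\|_1\|u\|_{W^{1,2}}$, which bounds the heat kernel at time $1$. For the induced metric, \eqref{sob} is the Michael-Simon inequality in $\R^m$~\cite[Theorem 18.6]{si}.

For the second metric, use a global orthonormal frame of $N$ to regard $\nu$ as a map $n:\Si\to S^2$. Then $dn=-A+O(1)$. Hence $\Phi(x)=(x,n(x))\in N\times S^2\subset\R^{m+3}$ induces a metric uniformly equivalent to ours. The area form of $S^2$ pulls back to $(-\frac12|A|^2+O(1+|A|))$ times the original area form of $\Si$. The latter is itself the pull-back of the 2-form $\iota_n\mathrm{vol}_N$ on $N\times S^2$. Taking a linear combination and extending it, we find a compactly supported 2-form $\omega$ on $\R^{m+3}$, depending only on $N$ and $b$, such that $\Phi^*\omega$ is at least the new area form.

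Let $D\subset\Si$ have area $V$ and boundary length $L$ in the new metric. By the isoperimetric theorem for currents~\cite[Theorem 30.1]{si}, $\Phi(\partial D)$ bounds a 2-current $S$ of mass at most $CL^2$, and $\Phi(D)-S$ bounds a 3-current of mass at most $C(V+L^2)^{3/2}$. By Stokes' Theorem,
\[
V\le\int_D\Phi^*\omega\le CL^2+C(V+L^2)^{3/2}.
\]
So $V\le CL^2$ when $V$ is smaller than a fixed constant, and $V^{1/2}\le C(L+V)$ for every $D$. The coarea formula now gives \eqref{sob}.
\end{proof}

\end{document}
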